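\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\P{\mathbb P}
\def\cD{\mathcal D}\def\cJ{\mathcal J}\def\cK{\mathcal K}\def\cO{\mathcal O}
\def\cP{\mathcal P}\def\cQ{\mathcal Q}
\def\fC{\mathfrak C}\def\M{\mathfrak M}\def\fo{\mathfrak o}\def\bp{\mathbf p}
\def\om{\omega}\def\si{\sigma}\def\Si{\Sigma}\def\De{\Delta}\def\ep{\varepsilon}
\def\lra{\longrightarrow}\def\ov{\overline}\def\wt{\widetilde}
\def\sgn{\mathrm{sgn}}\def\lk{\mathrm{lk}}\def\wgt{\mathrm{wt}}\def\wri{\mathrm{wr}}
\def\Im{\mathrm{Im}}

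\begin{document}

\title{Real Curves of All Genera and\\ the Kauffman Skein Module}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Welschinger's invariants of real symplectic sixfolds count real rational curves
through real points and conjugate pairs of points.
We construct invariant counts of real curves of all genera, with both kinds of constraints,
in real-orientable Fano sixfolds with null-homologous real locus.
Each curve is weighted by the class of its real locus in a skein module.
The wall-crossings at the two types of real nodes turn out to be the defining relations
of the Kauffman polynomial, with the required signs supplied by Mumford's isomorphism.
A specialization counts real curves with oriented ovals according to their writhe.
For $\C\P^3$, it refines Welschinger's invariants.
\end{abstract}

\tableofcontents

\section{Introduction}
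\label{intro_sec}

Let $(X,\om,\phi)$ be a compact connected \textsf{real symplectic sixfold},
so that $\phi$ is an involution with $\phi^*\om=-\om$, and let $Y\equiv X^{\phi}$ be its real locus.
If $B\in H_2(X;\Z)$ and $r,l\in\Z^{\ge0}$ satisfy
\begin{equation}\label{dim_e}
c_1(B)\equiv\langle c_1(X,\om),B\rangle=2r+4l,
\end{equation}
one expects finitely many real $J$-holomorphic degree~$B$ curves of each genus
to pass through $r$ points of~$Y$ and $l$ conjugate pairs of points of $X-Y$.

In genus~0, J.-Y.~Welschinger~\cite{Wel05,Wel07} attaches signs to these curves
so that their sum depends neither on~$J$ nor on the points.
J.~Solomon~\cite{Sol} interprets this sum as a count of disks.
For a Lagrangian which is not a real locus, counts of disks have to be corrected.
This is done with bounding chains by K.~Fukaya~\cite{Fuk} and by
J.~Solomon and S.~Tukachinsky~\cite{ST}, and with linking numbers in~\cite{Wel13}.
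X.~Chen~\cite{Chen} describes bounding chains geometrically, as a system of linking corrections,
and shows that these corrections vanish for real sixfolds.
Thus, the way the real curves are knotted and linked in~$Y$ plays no role in genus~0.

In positive genus, P.~Georgieva and A.~Zinger~\cite{GZ1} orient the moduli spaces of real maps
to real-orientable manifolds and obtain invariants with $r=0$.
These invariants do not record the real loci of the curves.
For $r>0$, their construction yields invariants in genus~1 under an additional condition on~$c_1$.
The difficulty is that a real point constraint has a sign only after
the real locus of the curve is oriented at that point.
Such orientations cannot in general be chosen consistently across the nodal curves.

The present paper removes both limitations by counting the curves of all genera together
and weighting each curve~$C$ by the link $\R C\equiv C\cap Y$.
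The mechanism is as follows.
Along a generic path of almost complex structures and constraints,
a curve may acquire a double point in~$Y$.
If the two branches are real, the link undergoes a crossing change.
If they are conjugate, the linking number of the curve with~$Y$ jumps by~2.
In both cases, the singular curve is also a nodal member of a family of curves
whose Euler characteristic is smaller by~2,
and this family passes from one real smoothing of the node to the other.
Let $z$ record the Euler characteristic and $a$ record the linking number.
Provided the signs work out, the total count is then unchanged modulo the relations
$$K_+-K_-=z\big(K^--K^+\big) \qquad\hbox{and}\qquad a-a^{-1}=z(\bigcirc-1),$$
where $K_{\pm}$ are the two crossings and $K^{\pm}$ are the two smoothings.
These relations define the Dubrovnik form of the Kauffman polynomial~\cite{Kau}.
The two types of nodes have to contribute with opposite signs.
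We show that they do, and that the reason is the congruence $3-13\equiv2$ mod~4,
in which 3 is the dimension of~$X$ and 13 is the exponent in Mumford's isomorphism.

The main statements are Theorem~\ref{main_thm} and Corollary~\ref{writhe_crl}.
The former provides invariants with values in a skein module of~$Y$,
with no restriction on the topology of~$Y$ other than that it bounds in~$X$.
The latter says that
$$\sum_{(C,O)}\sgn(C,O)\,q^{\wri(C,O)}\big(q-q^{-1}\big)^{-\chi(C)/2}$$
is an invariant for all $r$ and~$l$.
Here $O$ runs over orientations of~$\R C$ and $\wri$ is a version of
O.~Viro's encomplexed writhe~\cite{Viro}.
Proposition~\ref{P3_prp} recovers Welschinger's invariants of~$\C\P^3$
from the behavior of these sums at $q=1$ and computes the first cases.

The idea of reading wall-crossings as skein relations is due to T.~Ekholm and V.~Shende~\cite{ES1},
who count curves with boundary on a Lagrangian in its HOMFLYPT skein module;
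see~\cite{SZ} for a connection with Welschinger's invariants and \cite{Parker} for the signs.
Their counts do not involve an involution, and their links are oriented.
The curves in this paper need not be doubles of bordered curves, and their links are unoriented.
That orthogonal and symplectic Chern-Simons theories should govern real curves
is suggested in the physics literature~\cite{SV,BFM}.
Our compactness argument builds on that of A.~Doan and T.~Walpuski~\cite{DW1,DW2}.
It also needs Lemma~\ref{neck_lmm}, which is an analogue, with no a priori bound on the genus,
of the exclusion of ghost components at a double point in~\cite{ES2}.

\section{Setup and main statements}
\label{main_sec}

\subsection{Notation and terminology}
\label{notation_subs}

A \textsf{real bundle pair} over $(X,\phi)$ is a complex vector bundle with a conjugation lifting~$\phi$.
Following~\cite{GZ1}, a \textsf{real orientation} on $(X,\om,\phi)$ consists of
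a rank~1 real bundle pair~$L$, a homotopy class of isomorphisms
$\Lambda^3_{\C}TX\approx L^{\otimes2}$ of real bundle pairs,
and a spin structure on $TY\oplus2L_{\R}^*$ compatible with the orientation of~$Y$
that this isomorphism induces.
We fix a real orientation. In particular, $Y$ is oriented and $c_1(X,\om)$ is even.
We also assume that
\begin{equation}\label{Fano_e}
\om(B')>0~~\Longrightarrow~~c_1(B')>0\qquad\forall\,B'\in H_2(X;\Z)
\end{equation}
and fix an integral 4-chain~$\Gamma$ in~$X$ with $\partial\Gamma=Y$.
All of this is possible for $(\C\P^3,\R\P^3)$ and for $((\C\P^1)^3,(\R\P^1)^3)$, for example.

Let $\cJ$ be the space of $\om$-compatible almost complex structures~$J$ with $\phi^*J=-J$.
A \textsf{real $J$-map} is a $J$-holomorphic map $u:\Si\lra X$ from a closed, possibly disconnected,
Riemann surface with an anti-holomorphic involution~$\si$ such that $u\circ\si=\phi\circ u$.
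It is \textsf{simple} if it is injective outside of a finite set.
A \textsf{real $J$-curve}~$C$ is the image of a real $J$-map which is an embedding.
The involution may interchange components of~$C$, and the link $\R C$ may be empty.

Fix $B\neq0$, $r$, and $l$ satisfying~\eqref{dim_e}.
A \textsf{constraint} is a tuple
$$\bp=(p_1,\ldots,p_{r+l})\in Y^r\times(X-Y)^l$$
of points lying in distinct orbits of~$\phi$.
A map \textsf{passes through}~$\bp$ if its image contains all of these points.

\begin{dfn}\label{adm_dfn}
A pair $(J,\bp)$ is \textsf{admissible} if every simple real $J$-map through~$\bp$
of a degree~$B'$ with $c_1(B')\le c_1(B)$ satisfies $c_1(B')=c_1(B)$, is an embedding,
and is a regular point of the moduli space of real maps through~$\bp$.
\end{dfn}

By Lemma~\ref{generic_lmm}, a generic pair is admissible.

\subsection{Skein modules and weights}
\label{skein_subs}

An \textsf{$r$-marked link} in~$Y$ is an unoriented framed link, possibly empty,
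with $r$ distinct labeled points and an orientation of the link at each of these points.
Let $\cK_r(Y)$ be the $\Z[a^{\pm1},z^{\pm1}]$-module generated by the isotopy classes of $r$-marked links,
subject to the following relations.
\begin{enumerate}[label=(K\arabic*),leftmargin=*]
\item\label{K1_it} $K_+-K_-=z(K^--K^+)$ whenever the four links agree outside of a ball containing no marks
and are as follows in oriented coordinates $(w_1,w_2,w_3)$ on this ball.
In $K_+$ (resp.~$K_-$), the $w_1$-axis passes above (resp.~below) the $w_2$-axis.
The link $K^{\pm}$ is given by $w_1w_2=\pm1$ and $w_3=0$.
All four are framed by $\partial/\partial w_3$.
\item\label{K2_it} Adding a right-handed twist to the framing multiplies a link by~$a$.
\item\label{K3_it} $z\big((K\sqcup\bigcirc)-K\big)=(a-a^{-1})K$,
where $\bigcirc$ is an unmarked 0-framed unknot in a ball disjoint from~$K$.
\item\label{K4_it} Reversing the orientation at one mark multiplies a link by~$-1$.
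\end{enumerate}
The module $\cK_0(Y)$ is the usual \textsf{Kauffman skein module} of~$Y$.
For $Y=S^3$, the class of a link is its Kauffman polynomial~\cite{Kau};
for $Y=\R\P^3$, see~\cite{Mro}.

By \textsf{real coordinates} at $y\in Y$, we mean coordinates that identify a neighborhood of~$y$
with a neighborhood of $0\in\C^3$, $\phi$ with the complex conjugation,
$J(y)$ with the multiplication by~$\mathrm i$, and the orientation of~$Y$ with that of~$\R^3$.
For a 2-cycle~$S$ in $X-Y$, let $\ell(S)\equiv\pm S\cdot\Gamma$.
The sign is fixed by requiring that
\begin{equation}\label{ell_e}
\ell(S)=\deg\big(\Im:S\lra\R^3-\{0\}\big)
\end{equation}
for cycles contained in a real coordinate ball.

Let $C$ be a real $J$-curve through~$\bp$ and $\fo$ be a choice of orientations of~$\R C$ at $p_1,\ldots,p_r$.
For a framing~$\nu$ of~$\R C$, let $C_{\nu}$ be the cycle obtained by pushing a neighborhood of~$\R C$ in~$C$
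slightly in the direction of~$J\nu$. It is disjoint from~$Y$.
The \textsf{weight} of $(C,\fo)$ is
\begin{equation}\label{wt_e}
\wgt(C,\fo)\equiv a^{-\ell(C_{\nu})}\big[\R C,\nu,\fo\big]\in\cK_r(Y).
\end{equation}
It does not depend on~$\nu$.
Indeed, suppose that $C$ is locally the $w_1$-axis, with coordinate $\theta+\mathrm it$,
and that $\nu=(0,\cos\beta(\theta),\sin\beta(\theta))$.
The imaginary part of the push-off is then $(t,c\cos\beta,c\sin\beta)$, where $c=c(t)$ is a bump function.
If $\beta$ increases by $2\pi$, its degree relative to the case of a constant~$\beta$ is~$1$.
A right-handed twist thus increases $\ell(C_{\nu})$ by~1, which compensates for~\ref{K2_it}.

The definition~\eqref{wt_e} applies equally to embedded $\phi$-invariant surfaces
whose tangent planes are close to complex lines.
The weight is constant along isotopies through such surfaces.

\subsection{The invariants}
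\label{inv_subs}

In Section~\ref{orient_sec}, we assign a sign $\sgn(C,\fo)\in\{\pm1\}$ to every regular real $J$-curve through~$\bp$.
It is multiplicative under disjoint unions of real curves
and changes if the orientation at one mark is reversed.
By~\ref{K4_it}, the product $\sgn(C,\fo)\wgt(C,\fo)$ does not depend on~$\fo$.

\begin{thm}\label{main_thm}
Let $(X,\om,\phi)$ be a compact connected real symplectic sixfold with a real orientation,
which satisfies~\eqref{Fano_e} and whose real locus bounds a chain~$\Gamma$.
Let $B,r,l$ be as in~\eqref{dim_e}.
If $(J,\bp)$ is admissible, there are finitely many real $J$-curves~$C$ of degree~$B$ through~$\bp$,
of all topological types together. The element
\begin{equation}\label{Z_e}
Z_{B;r,l}\equiv\sum_C\sgn(C,\fo)\,z^{-\chi(C)/2}\,\wgt(C,\fo)\in\cK_r(Y)
\end{equation}
does not depend on~$J$ and depends on~$\bp$ only through the components of~$Y$ containing $p_1,\ldots,p_r$.
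\end{thm}

A different choice of~$\Gamma$ multiplies~\eqref{Z_e} by a power of~$a$.
For $r=0$, the relations~\ref{K1_it}-\ref{K3_it} are respected by sending $a$ and all links to~1.
The image of~\eqref{Z_e} is then the plain signed count of real curves of each Euler characteristic,
which is an invariant of the kind constructed in~\cite{GZ1}.
Theorem~\ref{main_thm} lifts it to the Kauffman skein module.

For $r>0$, this specialization is ruled out by~\ref{K4_it}, but another one is available.
Let $O$ be an orientation of~$\R C$ such that $(\R C,O)$ vanishes in $H_1(Y;\Q)$;
the empty link has one orientation.
The \textsf{writhe} of $(C,O)$ is
$$\wri(C,O)\equiv\lk\big(\R C,\R C+\nu\big)-\ell(C_{\nu})\in\Q,$$
where $\R C+\nu$ is the push-off of the oriented link along~$\nu$.
It does not depend on~$\nu$.
We write $\sgn(C,O)$ for the sign determined by the restriction of~$O$ to the marks.

\begin{crl}\label{writhe_crl}
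Under the assumptions of Theorem~\ref{main_thm}, the finite sum
\begin{equation}\label{W_e}
W_{B;r,l}(q)\equiv\sum_C\sum_O\sgn(C,O)\,q^{\wri(C,O)}\big(q-q^{-1}\big)^{-\chi(C)/2}
\end{equation}
has the same invariance property as~\eqref{Z_e}.
\end{crl}

\begin{rmk}\label{scope_rmk}
The assumption~\eqref{Fano_e} serves to exclude multiple covers;
we make no claim about Calabi-Yau sixfolds.
For an integrable~$J$, the sums~\eqref{Z_e} and~\eqref{W_e} count algebraic curves
whenever $(J,\bp)$ is admissible. This need not be the case in every degree.
\end{rmk}

\subsection{The projective space}
\label{P3_subs}

Let $X=\C\P^3$. The degree of the curves is then $d=r/2+l$, so $r$ is even.
We subtract a multiple of~$d$ from the writhe so that real lines have writhe~0.
We also multiply the signs by $(\pm1)^d$ so that the line through two real points,
with coherent orientations at these points, has sign~$+1$.
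Denote the resulting invariants~\eqref{W_e} by $W_{r,l}$ and define the connected invariants by
$$1+\sum_{(r,l)\neq0}W_{r,l}\frac{s^rt^l}{r!\,l!}
=\exp\bigg(\sum_{(r,l)\neq0}W^c_{r,l}\frac{s^rt^l}{r!\,l!}\bigg).$$

\begin{prp}\label{P3_prp}
Let $z=q-q^{-1}$.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item\label{lead_it} If $r>0$, the limit of $zW^c_{r,l}/2$ as $q\lra1$ exists.
Up to sign, it is Welschinger's invariant of~$\C\P^3$ for $r$ real points and $l$ conjugate pairs.
\item\label{low_it} $\displaystyle W_{2,0}=\frac2z,\qquad W_{4,0}=\frac{6(q+q^{-1})}{z^2},\qquad
W_{6,0}=\frac{2(7q^3+23q+23q^{-1}+7q^{-3})}{z^3}$\,.
\end{enumerate}
\end{prp}

In particular, $W^c_{4,0}=6(q+q^{-1}-2)/z^2$ is not zero,
although Welschinger's invariant vanishes in degree~2.

\section{Degenerations of real curves}
\label{degen_sec}

\subsection{Generic paths}
\label{generic_subs}

Let $(J_0,\bp_0)$ and $(J_1,\bp_1)$ be admissible pairs such that corresponding real points
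lie in the same components of~$Y$.
Since $\cJ$ is contractible and $X-Y$ is connected, they are joined by a path $(J_t,\bp_t)_{t\in[0,1]}$.
Let $\M$ be the space of pairs $(t,u)$, where $u$ is an isomorphism class of simple real $J_t$-maps
of degree~$B$ through~$\bp_t$. The topological type of the domain is arbitrary.

We call $(t,u)\in\M$ a \textsf{wall} if $u$ is an immersion with exactly one double point~$y$,
this point lies in~$Y$, and the two branches at~$y$ have distinct tangent lines.
Let $u^{-1}(y)=\{x_1,x_2\}$.
The wall has \textsf{type~H} if $\si$ fixes $x_1$ and~$x_2$, and \textsf{type~E} if $\si$ interchanges them.
Choose nonzero vectors $e_i\in T_{x_i}\Si$, which are fixed by~$\si$ for type~H and interchanged for type~E.
We denote their images in~$T_yX$ by the same letters.
For a path $u_{\tau}$ in~$\M$ with $u_0=u$, parametrized on a fixed smooth surface with involution, let
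\begin{equation}\label{De_e}
\De(\tau)\equiv\det\big(e_1,e_2,u_{\tau}(x_1)-u_{\tau}(x_2)\big)
\end{equation}
in real coordinates at~$y$. This number is real for both types.
Let $\dot\De$ be its derivative at $\tau=0$.

\begin{lmm}\label{generic_lmm}
A generic pair $(J,\bp)$ is admissible.
For a generic path between two admissible pairs, the following hold.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item\label{nocover_it} No simple real $J_t$-map of a degree~$B'$ with $c_1(B')<c_1(B)$ passes through~$\bp_t$.
\item The space~$\M$ is a transversely cut out one-dimensional manifold.
Each of its elements is an embedding or a wall.
\item At a wall, $y$ is not one of the constraints, and $\dot\De\neq0$ with respect to a coordinate~$\tau$ on~$\M$.
\end{enumerate}
\end{lmm}

\begin{proof}
The injective points~$x$ of a simple real map with $u(x)\notin Y$ are dense in its domain.
A variation of~$J$ supported near such a point~$u(x)$ extends by~$\phi$ to a variation in~$\cJ$.
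An element of the cokernel of the universal linearized operator thus vanishes on an open subset of each component,
and so everywhere by unique continuation.
This remains true if the variations of~$u$ are required to vanish to first order at finitely many points.
As in \cite[Sections~3.2-3.4]{MS} and~\cite{Wel07}, the universal moduli space is therefore a manifold,
and the evaluation of holomorphic 1-jets at points in distinct orbits of~$\si$ is a submersion on it.
At a point fixed by~$\si$, the evaluation takes values in the real jets.
By the Sard-Smale Theorem, all conditions below cut out manifolds of the expected dimensions for a generic path.

Choose a preimage of each~$p_i$, with the first~$r$ fixed by~$\si$.
The parametrized moduli space in degree~$B'$ then has dimension
$c_1(B')-2r-4l+1$, whatever the genus.
If a preimage of a real constraint is taken to be non-real instead, the dimension drops by~2.
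Since $c_1$ is even, this gives~\ref{nocover_it} and shows that $\M$ has dimension~1.
The possible singularities have the following codimensions:
\begin{center}
\begin{tabular}{l|c}
$\mathrm du(x)=0$, with $x$ real (resp.~non-real) & 2 (resp.~4)\\
$u(x)=u(x')$, with $x,x'$ real & 1\\
$u(x)=u(\si x)$, with $x$ non-real & 1\\
$u(x)=u(x')$, with $x$ real and $x'$ non-real & 3\\
$u(x)=u(x')$, with $x,x'$ non-real and $x'\neq\si x$ & 2
\end{tabular}
\end{center}
A second preimage of a constraint, a second double point, a triple point,
and a tangency of the two branches all have codimension at least~2.
Only the two conditions of codimension~1 can thus occur on~$\M$.
Their transversality means that the map $(\tau,x_1,x_2)\mapsto u_{\tau}(x_1)-u_{\tau}(x_2)$
has invertible differential, i.e.~$\dot\De\neq0$.
The same count without the parameter~$t$ shows that a generic pair is admissible.
\end{proof}

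From now on, the path is as in Lemma~\ref{generic_lmm}.
A wall~$(t,u)$ determines a real map~$u^{\vee}$ from the nodal curve obtained by identifying $x_1$ with~$x_2$.
Let $\ov\M$ be the union of~$\M$ with these nodal maps, with the Gromov topology.
Choose coordinates $\zeta_i$ at~$x_i$, compatible with~$\si$, such that $\partial/\partial\zeta_i=e_i$.
The real smoothings of the node are given by $\zeta_1\zeta_2=\ep$ with $\ep\in\R$.

Since $\dot\De\neq0$, the map $u^{\vee}$ is a regular isolated point of the parametrized space of nodal maps.
The standard gluing theorem for regular nodal maps thus identifies a neighborhood of~$u^{\vee}$ in~$\ov\M$
with an interval, with coordinate~$\ep$;
see \cite[Chapter~10]{MS} and \cite[Appendix~B]{Pardon}, and \cite{GZ1,ZinRT} for real maps.

\subsection{Curves near a double point}
\label{neck_subs}

We use the following known facts.
A \textsf{$J$-holomorphic cycle} is a finite sum of irreducible $J$-holomorphic curves
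with positive integer multiplicities. Suppose $J_i\lra J$ smoothly.
\begin{enumerate}[label=(G\arabic*),leftmargin=*]
\item\label{G1_it} A sequence of $J_i$-holomorphic cycles of bounded area in~$X$ has a subsequence converging to
a $J$-holomorphic cycle. The currents, the area measures, and the supports all converge;
see~\cite{DW1}, which relies on~\cite{DSS}.
\item\label{G2_it} Near a smooth point of multiplicity~1 of a limit,
the convergence is the smooth convergence of graphs; see~\cite{All,DW1}.
\item\label{G3_it} The area ratio $\theta_C(w,\rho)\equiv\mathrm{Area}(C\cap B_{\rho}(w))/(\pi\rho^2)$ satisfies
$\theta_C(w,\rho)\le(1+O(\rho'))\theta_C(w,\rho')$ for $\rho\le\rho'$.
\item\label{G4_it} A limit of rescalings of such cycles is a holomorphic cycle in~$\C^3$.
If its area ratios are bounded, it is algebraic, and its degree is the limit of the area ratios
as $\rho\lra\infty$; see~\cite{Chi}.
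\end{enumerate}

\begin{lmm}\label{neck_lmm}
Let $(t_i,u_i)\in\M$ be a sequence whose images~$C_i$ converge as cycles to the image~$C$ of a wall~$(t,u)$.
Let $P_1=\C e_1$ and $P_2=\C e_2$.
After passing to a subsequence, one of the following holds over a small ball around~$y$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item\label{disks_it} The preimage of the ball under~$u_i$ consists of two disks,
and these converge smoothly to the two branches of~$C$.
\item\label{annulus_it} The preimage of the ball is an annulus, which is embedded by~$u_i$.
There are $y_i\in Y$ and $\rho_i>0$ with $y_i\lra y$ and $\rho_i\lra0$ such that
$(C_i-y_i)/\rho_i$ converges smoothly on compact sets to one of the two conics
$$\big\{\zeta_1e_1+\zeta_2e_2:\zeta_1\zeta_2=\pm1\big\}.$$
For $A$ large, $R$ small, and $i$ large, the part of~$C_i$ in $\{A\rho_i\le|w-y_i|\le R\}$
consists of two graphs over annuli in $y_i+P_1$ and $y_i+P_2$, with arbitrarily small slopes.
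\end{enumerate}
\end{lmm}

\begin{proof}
We work in real coordinates at~$y$ and pass to subsequences as needed.
A \textsf{rescaled limit} is a limit of $(C_i-y_i)/R_i$ with $y_i\lra y$ and $R_i\lra0$.
Since $C$ has density~2 at~$y$, \ref{G3_it} and~\ref{G4_it} imply that
every rescaled limit is an algebraic cycle of degree at most~2.

{\it Step 1: the points at infinity of a rescaled limit of degree~2 are $P_1$ and~$P_2$.}
Denote these points by $Q_1,Q_2\in\C\P^2$; a priori, they may coincide.
Fix $\delta>0$. For $A$ large and $R$ small, let
$$N_i\equiv C_i\cap\big\{AR_i\le|w-y_i|\le R\big\}.$$
Translate $y_i$ to the origin, make $J_{t_i}$ standard there by a linear map tending to the identity,
and dilate by~$R^{-1/2}$.
The surface~$N_i$ now lies in the ball of radius about~$\sqrt R$,
and $|J_{t_i}(w)-\mathrm i|=O(\sqrt R\,|w|)$.

Let $\Pi:\C^3-\{0\}\lra\C\P^2$ be the projection.
The form $\Omega\equiv\om_0+\Pi^*\om_{\mathrm{FS}}$ is K\"ahler on the blowup of~$\C^3$ at the origin.
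Since $|\mathrm d\Pi|=O(1/|w|)$, the difference $J_{t_i}-\mathrm i$ has norm $O(\sqrt R)$ in the metric of~$\Omega$.
The area of any part of~$N_i$ in this metric is thus at most twice its $\Omega$-integral.
The integral of~$\om_0$ over~$N_i$ is~$O(R)$.
On the sphere of radius~$\rho$, the standard primitive of $\Pi^*\om_{\mathrm{FS}}$
is $\rho^{-2}$ times that of~$\om_0$.
By Stokes' Theorem, the integral of $\Pi^*\om_{\mathrm{FS}}$ over~$N_i$ is therefore,
up to a small error, $\pi$ times the difference of the area ratios of~$C_i$ at the two radii.
Both ratios are close to~2.
The area of~$N_i$ in the blowup is thus less than~$\delta$ for $A$ large, $R$ small, and $i$ large.

The monotonicity lemma for tame structures follows from the isoperimetric inequality for~$\Omega$,
and so its constants are uniform here.
It shows that every point of~$N_i$ lies within distance $O(\sqrt\delta)$ of~$\partial N_i$.
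By~\ref{G2_it}, the outer boundary of~$N_i$ consists of two circles, which $\Pi$ maps close to $P_1$ and~$P_2$.
It maps the inner boundary close to $\{Q_1,Q_2\}$.
Thus, $\Pi(N_i)$ lies in the $O(\sqrt\delta)$-neighborhood of these four points.

The component of~$N_i$ containing either outer circle reaches the inner boundary.
Otherwise, removing this component from~$C_i$ would leave a curve with area ratio at most about~1 at radius~$R$
and about~2 at radius~$AR_i$, contrary to~\ref{G3_it}.
Each of $P_1$ and $P_2$ is thus within distance $O(\sqrt\delta)$ of $\{Q_1,Q_2\}$.
Since $\delta$ is arbitrary and $P_1\neq P_2$, the claim follows.

{\it Step 2: the scale.}
Let $\rho_i$ be the infimum of the radii~$\rho$ such that $\theta_{C_i}(w,\rho)\ge3/2$
for some~$w$ in a fixed small ball around~$y$.
Choose a point~$y_i$ at which it is attained;
if $\rho_i=0$, this means that the density of~$C_i$ at~$y_i$ is at least~$3/2$.
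Since $C$ has density~2 at~$y$ and density~1 at its other points, $\rho_i\lra0$ and $y_i\lra y$.

Suppose $R_i\lra0$ and $\rho_i/R_i\lra0$.
By~\ref{G3_it}, the rescaled limit around~$y_i$ has density at least~$3/2$ at the origin.
It is therefore a cone of degree~2, and equals $P_1\cup P_2$ by Step~1.
This holds for all such sequences~$R_i$.
By~\ref{G2_it}, $C_i$ thus consists of two graphs over $\{A\rho_i\le|w-y_i|\le R\}$ as in~\ref{annulus_it}.
If $\rho_i=0$, these graphs are punctured disks, and we obtain two disks as in~\ref{disks_it}.

Suppose $\rho_i>0$ and let $Z$ be the limit of $(C_i-y_i)/\rho_i$.
It has an area ratio of at least~$3/2$, and so has degree~2.
Its area ratios at radii less than~1 are at most~$3/2$, and so it is smooth and has multiplicity~1.
By Step~1, $Z$ is either a pair of disjoint lines or a hyperbola with asymptotic directions $P_1$ and~$P_2$.
The convergence to~$Z$ is smooth by~\ref{G2_it}.
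In the first case, we again obtain two disks.
Whenever there are two disks, each converges to one branch with multiplicity~1, and so smoothly.

In the second case, we obtain an embedded annulus.
The point $\phi(y_i)$ has the same defining property as~$y_i$.
If $|y_i-\phi(y_i)|/\rho_i$ were unbounded,
the rescaled limit $P_1\cup P_2$ at the scale $|y_i-\phi(y_i)|$ would have two points of density~2.
We may thus replace $y_i$ by its real part, so that $Z$ is real.
A real translation and a dilation bring $Z$ to the stated form.
\end{proof}

\subsection{Compactness}
\label{cmpt_subs}

\begin{prp}\label{cmpt_prp}
The space~$\ov\M$ is a compact one-dimensional manifold with finitely many walls.
Its boundary consists of the real curves of degree~$B$ for $(J_0,\bp_0)$ and $(J_1,\bp_1)$.
\end{prp}

\begin{proof}
Let $(t_i,u_i)$ be a sequence in~$\M$.
By~\ref{G1_it}, we may assume that $t_i\lra t$ and that the images converge to
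a $J_t$-holomorphic cycle $\sum m_jC_j$ of degree~$B$.
This cycle is $\phi$-invariant and its support contains~$\bp_t$.
The normalization of the support is a simple real map~$u$ through~$\bp_t$.
If some $m_j>1$, then \eqref{Fano_e} gives $c_1(\sum[C_j])<c_1(B)$,
contrary to Lemma~\ref{generic_lmm}\ref{nocover_it}.
Thus, $(t,u)\in\M$.

If $u$ is an embedding, the sequence converges to~$u$ by~\ref{G2_it}.
Otherwise, $u$ is a wall, and \ref{G2_it} applies away from~$y$.
In the case~\ref{disks_it} of Lemma~\ref{neck_lmm}, the sequence converges to~$u$.
In the case~\ref{annulus_it}, the domains have a fixed topological type, and so a Gromov limit exists.
The preimage of a ball around~$y$ is an annulus.
This leaves no room for a stable constant component, and so the limit is~$u^{\vee}$.
Since $\M$ is dense in~$\ov\M$ by the gluing theorem, $\ov\M$ is compact.

The space~$\ov\M$ is a manifold by Lemma~\ref{generic_lmm} and the gluing theorem.
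The walls are isolated in~$\M$ because $\dot\De\neq0$.
They do not accumulate at a nodal map, by Lemma~\ref{neck_lmm}\ref{annulus_it}.
There are thus finitely many of them.
\end{proof}

\section{Proofs of the main statements}
\label{pf_sec}

\subsection{Weights at a wall}
\label{wall_subs}

Let $(t,u)$ be a wall.
Denote by $C_{\pm}$ the curves in~$\M$ near~$u$ with $\pm\De>0$
and by $C^{\pm}$ the curves near~$u^{\vee}$ with $\pm\ep>0$.
These four curves are close to each other near the constraints.
We use the same orientations~$\fo$ for all of them and omit $\fo$ from the notation.

\begin{lmm}\label{wall_lmm}
With the notation as above, $\chi(C^{\pm})=\chi(C_{\pm})-2$ and
$$\wgt(C_+)-\wgt(C_-)=z\big(\wgt(C^+)-\wgt(C^-)\big)\cdot
\begin{cases}-1&\hbox{for type H};\\ +1&\hbox{for type E}.\end{cases}$$
\end{lmm}

\begin{proof}
The first claim is clear.
For~$C^{\pm}$, the sign of the conic in Lemma~\ref{neck_lmm}\ref{annulus_it} is the sign of~$\ep$.
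Indeed, both signs record which real half-branches are joined for type~H,
and whether the annulus has real points for type~E.
By Lemma~\ref{neck_lmm} and $\dot\De\neq0$, we can thus isotope the four curves,
through invariant surfaces with nearly complex tangent planes,
so that they agree outside of a ball around~$y$ and are given by the models below inside.
The small heights~$h$ in these models are cut off to~0 near the boundary of the ball.
We frame all real loci in the ball by $\partial/\partial w_3$ and compare the numbers~$\ell$ using~\eqref{ell_e}.
Let
$$\mathbb H\equiv\big\{v\in\R^3-\{0\}:v_3\ge0\big\}.$$
Since $\mathbb H$ is contractible, two push-offs which agree outside of the ball
have the same value of~$\ell$ if their imaginary parts inside the ball lie in~$\mathbb H$.

For type~H, choose the coordinates so that $e_1=(1,0,0)$ and $e_2=(0,1,0)$. The models are
$$C_{\pm}=\{(\zeta,0,h)\}\cup\{(0,\zeta,-h)\}~~\hbox{with}~\pm h>0,\qquad
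C^{\pm}=\{w_1w_2=\ep,~w_3=0\}.$$
The imaginary parts of all four push-offs lie in~$\mathbb H$, and so the four values of~$\ell$ agree.
The real loci are the links $K_{\pm}$ and~$K^{\pm}$ of~\ref{K1_it}. This gives the claim.

For type~E, choose the coordinates so that $e_1=(1,\mathrm i,0)$ and $e_2=(1,-\mathrm i,0)$. The models are
$$C_{\pm}=\{(\zeta,\mathrm i\zeta,\mathrm ih)\}\cup\{(\zeta,-\mathrm i\zeta,-\mathrm ih)\},\qquad
C^{\pm}=\{w_1^2+w_2^2=4\ep,~w_3=0\}.$$
The determinant~\eqref{De_e} equals~$4h$, and so $\pm h>0$ for~$C_{\pm}$.
The curves $C_{\pm}$ and~$C^-$ have the same real locus~$K$, while $\R C^+=K\sqcup\bigcirc$.
The imaginary parts of the push-offs of $C^+$ and~$C^-$ lie in~$\mathbb H$,
and so they have the same value~$\ell_0$ of~$\ell$.
The imaginary parts of the two disks of~$C_{\pm}$ are
$$(\Im\,\zeta,\,\mathrm{Re}\,\zeta,\,h)\qquad\hbox{and}\qquad(\Im\,\zeta,\,-\mathrm{Re}\,\zeta,\,-h).$$
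Each covers a hemisphere with sign $-\sgn\,h$, and exactly one of them covers the lower hemisphere.
Moving that disk into~$\mathbb H$ would yield the value~$\ell_0$.
It follows that the value of~$\ell$ for~$C_{\pm}$ is $\ell_0\mp1$. By~\ref{K3_it},
$$\wgt(C_+)-\wgt(C_-)=a^{-\ell_0}(a-a^{-1})K
=z\,a^{-\ell_0}\big((K\sqcup\bigcirc)-K\big)=z\big(\wgt(C^+)-\wgt(C^-)\big).\qedhere$$
\end{proof}

\subsection{Invariance}
\label{invpf_subs}

\begin{proof}[{\bf Proof of Theorem~\ref{main_thm}}]
The sum~\eqref{Z_e} is finite by Proposition~\ref{cmpt_prp}.
A local choice of~$\fo$ orients~$\ov\M$ as in Section~\ref{orient_sec},
and the induced signs of the boundary points are $\sgn(C,\fo)$ at $t=1$ and $-\sgn(C,\fo)$ at $t=0$.
The function $z^{-\chi(C)/2}\wgt(C,\fo)$ is locally constant on the complement of the walls and the nodal maps.
Its product with the orientation does not depend on~$\fo$.
The difference between the sums~\eqref{Z_e} for $t=1$ and $t=0$ is therefore
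the sum of the jumps of this function, taken in the direction of the orientation.

Let $u$ be a wall, $\chi$ be the Euler characteristic of its domain,
and $\tau$ be an oriented coordinate on~$\M$ near~$u$.
The jump at~$u$ is
$$\sgn(\dot\De)\,z^{-\chi/2}\big(\wgt(C_+)-\wgt(C_-)\big).$$
By Proposition~\ref{orient_prp}, the jump at~$u^{\vee}$ is
$$\pm\,\sgn(\dot\De)\,z^{1-\chi/2}\big(\wgt(C^+)-\wgt(C^-)\big),$$
with the plus sign for type~H and the minus sign for type~E.
By Lemma~\ref{wall_lmm}, the two jumps cancel.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{writhe_crl}}]
Set $a=q$ and $z=q-q^{-1}$. For an $r$-marked link $(K,\nu,\fo)$, let
$$\varrho(K,\nu,\fo)\equiv\sum_O(-1)^{m(O,\fo)}q^{\lk(K,K+\nu)}.$$
The sum is over the rationally null-homologous orientations~$O$ of~$K$,
and $m(O,\fo)$ is the number of marks at which $O$ and~$\fo$ differ.
The map~$\varrho$ clearly respects \ref{K2_it} and~\ref{K4_it}.
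It respects~\ref{K3_it} because the unknot has two orientations.

For~\ref{K1_it}, fix an orientation of the common part of the four links outside of the ball.
This determines $m(O,\fo)$ and the homology class.
If the orientation extends over~$K_{\pm}$, it extends over exactly one of the smoothings:
over~$K^-$ if the crossing of~$K_+$ is positive, and over~$K^+$ if it is negative.
The self-linking number of a crossing is that of this smoothing plus the sign of the crossing.
The relation thus reduces to $q-q^{-1}=z$.
If the orientation does not extend over~$K_{\pm}$, it extends over both smoothings or over neither.
In the former case, the two smoothings differ by an oriented planar band and have the same self-linking number,
and so their contributions cancel.
Thus, $\varrho$ descends to~$\cK_r(Y)$. It maps \eqref{Z_e} to~\eqref{W_e}.
\end{proof}

\subsection{Computations for $\C\P^3$}
\label{P3pf_subs}

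\begin{proof}[{\bf Proof of Proposition~\ref{P3_prp}\ref{lead_it}}]
Choose $(J,\bp)$ generic, so that all subsets of the constraints are admissible.
A real curve through~$\bp$ is then the same as a collection of curves through the blocks of a partition of~$\bp$,
each of which is connected or consists of two conjugate components.
The signs are multiplicative.
The writhe of a union is the sum of the writhes plus twice the sum of the pairwise linking numbers.
Write each factor $q^{2\lk}$ as $1+(q^{2\lk}-1)$ and expand.
This expresses $W^c_{r,l}$ as a sum over such collections and over connected graphs on their members,
with the weight $q^{2\lk}-1=O(z)$ on each edge.

Since $r>0$, every member in a nonzero term has nonempty real locus and is thus connected.
A graph with $e$ edges on curves of genera $g_1,\ldots,g_v$ contributes $O(z^{e+\sum(g_j-1)})$.
Only the trees of rational curves contribute to the order~$z^{-1}$.
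Every member passes through an even number of real points.
Reversing the orientation of a leaf thus preserves the sign and negates the linking number on its edge.
Hence, the trees with $v\ge2$ cancel to this order.
The limit of $zW^c_{r,l}/2$ is therefore the signed count of connected real rational curves.

Our signs and Welschinger's both come from relative orientations of the evaluation map
on the space of marked real rational curves; see~\cite{Sol} for the latter.
Both are unchanged by relabeling the real points and by interchanging the two points of a conjugate pair.
These operations act transitively on the components of this space.
The two signs thus agree up to a factor depending only on~$(r,l)$.
\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{P3_prp}\ref{low_it}}]
We use the standard complex structure and $2d\le6$ general real points.
The only curves of degree at most~$d$ through these points are the unions of $d$ disjoint lines
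and, if $d=3$, one twisted cubic.
All of them are regular, and so this pair is admissible.
Two disjoint oriented lines have $2\lk=\pm1$. This gives $W_{2,0}$ and~$W_{4,0}$.

Three lines contribute $z^{-3}(2q^{3\varkappa}+6q^{-\varkappa})$,
where $\varkappa=\pm1$ is the product of the three numbers $2\lk$.
Parametrize the cubic~$C$ as $[1,t,t^2,t^3]$ in suitable coordinates,
and orient each chord from the smaller value of~$t$ to the larger.
By the Vandermonde formula, two chords have $2\lk=c$ if their endpoints do not interlace and $2\lk=-c$ if they do.
Here $c=\pm1$ is the handedness of~$C$.
Of the 15 matchings of six ordered points, 8 have an even number of interlacing pairs.

Rescaling the coordinates degenerates~$C$ to a chain of three coordinate lines, of which it is the oriented smoothing.
By the type~H model in the proof of Lemma~\ref{wall_lmm}, the writhe of an oriented smoothing
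is the average of the writhes of the two crossings.
Thus, $\wri(C)$ is twice the linking number of the two end lines of the chain, which is~$c$. We obtain
$$W_{6,0}=\frac{8(2q^{3c}+6q^{-c})+7(2q^{-3c}+6q^{c})}{z^3}+\frac{2\,\sgn(C)\,q^{c}}{z}\,.$$
Both values of~$c$ occur.
The first terms for $c=1$ and $c=-1$ differ by~2.
Corollary~\ref{writhe_crl} thus forces $\sgn(C)=-1$ in both cases, and the formula follows.
\end{proof}

\section{Orientations}
\label{orient_sec}

Section~\ref{curves_subs} orients a line associated with the domain of a real map.
Section~\ref{Ms_subs} combines this with the real orientation on~$X$ to orient the moduli spaces.
Section~\ref{nodal_subs} compares the orientations at a wall and at the associated nodal map.
All determinant lines are graded by the parity of the index, and we use the Koszul sign rule;
see~\cite{KM,ZinDet}.
The determinant of a complex-linear operator is even and carries the complex orientation.

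\subsection{Determinant lines of nodal curves}
\label{curves_subs}

Let $\fC$ be the stack of compact nodal curves, not necessarily connected or stable.
Its components are indexed by the \textsf{types}, i.e.~the unordered tuples of
the arithmetic genera of the connected components.
Let $\delta$ be the divisor of singular curves, $\lambda\equiv\det H^*(\Si;\cO)$,
and $\cD$ be the determinant of the deformations of~$\Si$ minus its infinitesimal automorphisms.
Define
$$\cP\equiv\det H^*\big(\Si;\cO^{\oplus3}\big)\otimes\cD,\qquad
\cQ\equiv\lambda^{-5}\otimes\cO(\delta).$$
The line~$\cP$ is even.
For connected curves, Mumford's isomorphism gives
$$\cD^{-1}\approx\lambda^{13}\otimes\cO(-2\delta);$$
see \cite{Mum,HM}, and \cite{Del,Sai} for the functorial version.
It is defined over~$\R$ and yields an isomorphism
\begin{equation}\label{M_e}
M:\cP\lra\cQ^{\otimes2}.
\end{equation}
For a disconnected curve, we take the product of these isomorphisms over the components.
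This does not depend on their order, because $\cP$ is even and the target is a square.

Let $\wt\Si$ be the normalization of~$\Si$ at one node, $x_1,x_2\in\wt\Si$ be the preimages of the node,
and $e_i\in T_{x_i}\wt\Si$ be nonzero.
The map $f\mapsto f(x_1)-f(x_2)$ gives an exact sequence
$$0\lra\cO_{\Si}\lra\cO_{\wt\Si}\lra\C\lra0.$$
The deformations of~$\Si$ are those of~$\wt\Si$, the motions of $x_1$ and~$x_2$,
and the smoothing line $T_{x_1}\wt\Si\otimes T_{x_2}\wt\Si$.
The last line is also the contribution of the node to~$\cO(\delta)$.
The standard bases of $\C$ and~$\C^3$, along with $e_1\wedge e_2$ and $e_1\otimes e_2$, thus determine isomorphisms
$$\beta:\cP(\Si)\lra\cP(\wt\Si)\qquad\hbox{and}\qquad\gamma:\cQ(\Si)\lra\cQ(\wt\Si).$$
They have the following properties.
\begin{enumerate}[label=(N\arabic*),leftmargin=*]
\item\label{N1_it} Multiplying $e_i$ by~$c$ multiplies $\beta$ by~$c^{-2}$ and $\gamma$ by~$c^{-1}$.
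\item\label{N2_it} Interchanging $(x_1,e_1)$ with $(x_2,e_2)$ multiplies $\beta$ by $(-1)^3(-1)=1$
and $\gamma$ by $(-1)^5=-1$.
\item\label{N3_it} The isomorphisms~$\beta$ at two different nodes commute, since each removes
a space of virtual dimension $-3+2+1=0$. So do the isomorphisms $\gamma^{\otimes2}$.
\end{enumerate}

\begin{lmm}\label{Mumford_lmm}
The isomorphism~\eqref{M_e} can be multiplied by a sign on each component of~$\fC$ so that
\begin{equation}\label{clutch_e}
\gamma^{\otimes2}\circ M=c\,M\circ\beta\qquad\hbox{with}\quad c>0
\end{equation}
at every node, and so that $M$ is multiplicative under disjoint unions.
\end{lmm}

\begin{proof}
By \ref{N1_it} and~\ref{N2_it}, the equality in~\eqref{clutch_e} defines a nowhere zero regular function~$c$
on the stack of curves with a distinguished node.
Each component of this stack is dominated by a product of Deligne-Mumford spaces,
which is connected and proper.
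Since everything is defined over~$\R$, $c$ is a real constant on each component.
We view such a component as an arrow~$f$ from the type of~$\wt\Si$ to the type of~$\Si$.
It either joins two connected components or raises the genus of one of them.
Any two arrows $f,g$ starting at the same type are realized simultaneously by a curve with two nodes.
This gives an arrow~$g'$ following~$f$ and an arrow~$f'$ following~$g$ with the same endpoint.
By~\ref{N3_it},
\begin{equation}\label{square_e}
c(f)c(g')=c(g)c(f').
\end{equation}

We choose the signs by induction on the number~$k$ of connected components.
Exactly one arrow starts at each connected type. We make these arrows positive by induction on the genus.
Suppose $k\ge2$ and all arrows starting at types with fewer than~$k$ components are positive.
For each type with $k$ components, choose a joining arrow~$f$ and fix the sign of~$M$ on this type so that $c(f)>0$.
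If $g$ is another joining arrow, then $g'$ and~$f'$ start at types with $k-1$ components,
and so $c(g)>0$ by~\eqref{square_e}.
If $g$ raises the genus, then $g'$ starts at a type with $k-1$ components
and $f'$ is a joining arrow starting at a type with $k$~components.
Both are positive, and so $c(g)>0$ again.

The isomorphism for $\Si_1\sqcup\Si_2$ now differs from the product of those for $\Si_1$ and~$\Si_2$
by a sign depending on the two types.
By~\eqref{clutch_e}, this sign is unchanged if either type is moved along an arrow.
Any two nonempty types are connected by arrows, and so this sign is constant.
If it is negative, we replace $M$ by~$-M$ on all types.
\end{proof}

An anti-holomorphic involution on~$\Si$ induces conjugations on $\cP(\Si)$ and~$\cQ(\Si)$.
Denote their fixed lines by $\cP_{\R}$ and~$\cQ_{\R}$.
We orient~$\cP_{\R}$ by the vectors $M^{-1}(v\otimes v)$ with $v\in\cQ_{\R}-\{0\}$.
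This orientation varies continuously in families of real nodal curves.

\begin{crl}\label{beta_crl}
Let $\Si$ be a real curve with a real node and $e_1,e_2$ be as in Section~\ref{generic_subs}.
The isomorphism~$\beta$ restricts to an isomorphism of the real lines.
It preserves the orientations for type~H and reverses them for type~E.
\end{crl}

\begin{proof}
For type~H, both $\beta$ and~$\gamma$ commute with the conjugations.
For type~E, the involution interchanges $(x_1,e_1)$ with $(x_2,e_2)$.
By~\ref{N2_it}, $\beta$ then commutes with the conjugations and $\gamma$ anti-commutes with them.
Thus, $\gamma(v)=\mathrm i\wt v$ with $\wt v$ real and $\gamma^{\otimes2}(v\otimes v)=-\wt v\otimes\wt v$.
The claim now follows from~\eqref{clutch_e}.
\end{proof}

\subsection{Moduli spaces}
\label{Ms_subs}

Let $u$ be a real map through~$\bp$ from a curve~$\Si$ which is smooth or has one real node.
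Let $s_i\in\Si$ be the preimage of~$p_i$ and $D_u$ be the linearized Cauchy-Riemann operator
on the real sections of~$u^*TX$.
The determinant of the virtual tangent space of the moduli space at~$u$ is
\begin{equation}\label{La_e}
\Lambda(u)\equiv\det D_u\otimes\cD_{\R}\otimes
\bigotimes_{i\le r}\Big(T_{s_i}\Si^{\si}\otimes(\det T_{p_i}Y)^{-1}\Big)\otimes
\bigotimes_{i>r}\Big(\det T_{s_i}\Si\otimes(\det T_{p_i}X)^{-1}\Big).
\end{equation}
The factors indexed by~$i$ are even.
We orient them by~$\fo$ and the orientation of~$Y$ if $i\le r$, and by the complex structures if $i>r$.
The latter orientation is unchanged if $(s_i,p_i)$ is replaced by its conjugate.

By \cite[Proposition~5.2]{GZ1} and its extension to nodal curves in~\cite{GZ2},
there is a unique homotopy class of isomorphisms
\begin{equation}\label{triv_e}
u^*\big(TX\oplus2L^*\big)\approx\Si\times\C^5
\end{equation}
of real bundle pairs which induces the given spin structure over~$\Si^{\si}$
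and the given homotopy class of trivializations of the top exterior power.
These conditions are preserved by deformations, by smoothing the node, and by pulling back to the normalization.

Take a real Cauchy-Riemann operator on~$u^*L^*$.
Its double on~$2u^*L^*$ is its complexification and so has a complex orientation.
The same applies to the last two summands of $\cO^{\oplus5}$.
Since the real Cauchy-Riemann operators on a given bundle pair form an affine space,
\eqref{triv_e} thus determines an isomorphism
\begin{equation}\label{reduce_e}
\det D_u\approx\det H^*\big(\Si;\cO^{\oplus3}\big)_{\R}
\end{equation}
of graded lines, up to a positive multiple.
The orientation of~$\cP_{\R}$ now orients~$\Lambda(u)$.
We call this the \textsf{preliminary orientation}.
It is multiplicative under disjoint unions and continuous along~$\ov\M$, including at the nodal maps.

At a point of~$\M$, the line $T(u)\equiv\R\partial_t\otimes\Lambda(u)$ is the tangent line of~$\M$.
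At a nodal map, it is the real smoothing line $\R\partial_{\ep}$.
Gluing identifies it with the tangent lines at the nearby points of~$\ov\M$,
taking $\partial_{\ep}$ to the direction of increasing~$\ep$.
We thus obtain an orientation of~$\ov\M$ for each local choice of~$\fo$.

\subsection{Nodal strata}
\label{nodal_subs}

\begin{lmm}\label{kappa_lmm}
There is a universal sign $\kappa\in\{\pm1\}$ with the following property.
Let $u$ be a wall and $\tau$ be a coordinate near~$u$ compatible with the preliminary orientation.
The preliminary orientation near~$u^{\vee}$ is then given by
$\kappa\,\sgn(\dot\De)\partial_{\ep}$ for type~H and by $-\kappa\,\sgn(\dot\De)\partial_{\ep}$ for type~E.
\end{lmm}

\begin{proof}
A real section over the nodal curve is a real section~$\xi$ over its normalization with $\xi(x_1)=\xi(x_2)$.
The difference $\xi(x_1)-\xi(x_2)$ lies in the space~$N_{\R}$, which is
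$T_yY$ for type~H and $\mathrm iT_yY$ for type~E.
Along with the description of the deformations of a nodal curve in Section~\ref{curves_subs}, this gives
$$T(u^{\vee})\approx T(u)\otimes\det\big(T_{x_1}\Si\oplus T_{x_2}\Si\big)_{\R}\otimes(\det N_{\R})^{-1}
\otimes\big(T_{x_1}\Si\otimes T_{x_2}\Si\big)_{\R}.$$
Complexify this isomorphism.
Trivialize the last three factors by $e_1\wedge e_2$, a positive volume element of~$T_yY$, and $e_1\otimes e_2$.
For type~H, all three of these are real. For type~E, the first two are imaginary and the third is real.
In either case, we obtain a real isomorphism
$$b:T(u^{\vee})\lra T(u).$$

The trivialization~\eqref{triv_e} for~$u^{\vee}$ pulls back to the one for~$u$.
At~$y$, it is an orientation-preserving isomorphism $T_yY\oplus2L^*_{\R}|_y\approx\R^5$.
The normalization sequences for $2L^*$ and~$\cO^{\oplus2}$ are complex-linear and so respect the complex orientations.
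Under~\eqref{reduce_e}, $b$ thus corresponds to a positive multiple of~$\beta$.
By Corollary~\ref{beta_crl}, $b$ preserves the preliminary orientations for type~H and reverses them for type~E.

On the other hand, the nodal stratum is the zero set of the map
$$(\tau,x_1,x_2)\mapsto u_{\tau}(x_1)-u_{\tau}(x_2).$$
The identification $T(u^{\vee})=\R\partial_{\ep}$ is obtained by canceling the remaining three factors above
by means of the differential of this map.
After complexification, this differential has determinant~$-\dot\De$
with respect to the basis $(e_1,e_2,\partial_{\tau})$ and the chosen volume element, for both types.
Thus, $b(\partial_{\ep})$ is a positive multiple of $\kappa\,\sgn(\dot\De)\partial_{\tau}$.
The sign~$\kappa$ comes only from reordering factors of ranks $1,2,3,1$,
and so it is the same for all walls of both types.
\end{proof}

We now multiply the preliminary orientation of~$\Lambda(u)$ by $\kappa^{\chi(\cO_{\Si})}$.
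The exponent is additive under disjoint unions and is constant along the components of~$\ov\M$.
At a regular isolated curve~$C$, the line~\eqref{La_e} is canonically~$\R$.
We define $\sgn(C,\fo)$ to be $+1$ if the resulting orientation is the standard one, and $-1$ otherwise.
Since $\chi(\cO_{\Si})$ drops by~1 from~$u$ to~$u^{\vee}$, Lemma~\ref{kappa_lmm} gives the statement
used in the proof of Theorem~\ref{main_thm}.

\begin{prp}\label{orient_prp}
Let $u$ be a wall and $\tau$ be an oriented coordinate on~$\M$ near~$u$.
The space~$\ov\M$ is oriented near~$u^{\vee}$ by $\sgn(\dot\De)\partial_{\ep}$ for type~H
and by $-\sgn(\dot\De)\partial_{\ep}$ for type~E.
\end{prp}

\end{document}
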